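\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\bR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\vep}{\varepsilon}
\newcommand{\eh}{{\textstyle\frac12}}
\newcommand{\LA}{\langle}
\newcommand{\RA}{\rangle}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Disintegration of Gravitating $n$-Body Systems\\ by an Arbitrarily Light Body}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Newtonian motion, in the plane or in space, of $n\geq3$ bodies of
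arbitrary masses together with one body of small mass $\vep$.

We show that the light body can break up every system of negative energy.
Arbitrarily near any initial state of the $n$ heavy bodies, and for all small
$\vep$, there start collision-free solutions in which they separate forever into
single bodies and binaries. The initial kinetic energy of the light body is
arbitrarily small.

For planetary systems on KAM tori, and for other motions without exponential
instability, an initial speed independent of $\vep$ suffices. The break-up then
takes a time of order at most $\ln(1/\vep)$.

The proof turns the symbolic dynamics of the $n$-centre problem at large energies
into a control system for the heavy bodies, and solves the resulting control problem.
\end{abstract}

\tableofcontents

\section{Introduction}

The {\em $n$-body problem} of celestial mechanics in dimension $d\in\{2,3\}$ has
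the energy function
\begin{equation}\label{H}
H(q,\dot q):=\sum_{i=1}^n\eh m_i|\dot q_i|^2-U(q),\qquad
U(q):=\sum_{i<j}\frac{m_im_j}{r_{ij}},
\end{equation}
with masses $m_i>0$ and distances $r_{ij}:=|q_i-q_j|$. Two bodies of negative
energy stay together. For $n\geq3$ the conservation laws no longer prevent escape,
and the {\em stability problem} asks when escape actually occurs.

For planetary systems, KAM theory gives a set of positive measure of
quasi-periodic motions \cite{Ar,Fe,CP}. Herman \cite{He} asked whether unbounded
motions are nevertheless dense, and this is open. Unstable motions have been
constructed in special parts of phase space: near triple collision \cite{Mo1},
near parabolic infinity \cite{GMPS,GK}, and in hierarchical systems with widely
separated orbits. In the last setting Clarke, Fejoz and Guardia \cite{CFG1,CFG2}
obtained large changes of eccentricities, inclinations and a semimajor axis.

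Here we prove an instability theorem that holds for all masses $m_1,\ldots,m_n$
and all states of negative energy. We allow ourselves one additional body, whose
mass $\vep$ is as small as we like.
\begin{itemize}
\item
Near {\em every} state of negative energy, the light body can start a process
after which no three bodies remain together. It needs arbitrarily little kinetic
energy for this (Theorem \ref{thm:A}).
\item
If the heavy bodies form a planetary system on a KAM torus, then the light body
may enter as a comet whose speed does not depend on $\vep$. After a time
$\cO(\ln(1/\vep))$ all planets, with at most one exception, are escaping from the
sun (Theorem \ref{thm:B}).
\end{itemize}

Our starting point is the work \cite{Kn} of Knauf on the {\em $n$-centre problem}.
He showed that a fast particle can visit $n$ fixed non-collinear Coulombic centres
in any order, and proposed this as a basis for studying a fast test body among $n$
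moving bodies. We let the centres move, and we let the fast body act back on them.
While it travels to and fro between two heavy bodies, it pushes them apart like a
gas of one molecule. It gains energy when they approach and loses energy when they
recede. So by choosing its itinerary we can draw energy from the heavy bodies and
then use that energy to steer them.

Several ingredients have precedents. Shadowing of chains of near-collisions is the
subject of the theory of second species orbits, see Bolotin and MacKay
\cite{BM,Bo}. Gelfreich and Turaev \cite{GT} obtained unbounded growth of energy
in slowly driven systems by switching between periodic orbits. A body shuttling
between others drives the non-collision singularities of Xia \cite{Xi} and Xue
\cite{Xu}. The use of recurrence to reverse time in a control system goes back to
Lobry \cite{Lo}, and a related idea appears in Arnold diffusion \cite{GLS}. To our
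knowledge it has not been shown before that an arbitrarily light body can destroy
an arbitrarily given system.

\paragraph{Survey of Results}

The two theorems are stated in {\bf Sect.\ \ref{sect:def}}. There we also describe
an open set of {\em dispersing} states, from which disintegration can no longer be
undone. Our task is to reach that set in finite time.

In {\bf Sect.\ \ref{sect:single}} we describe one near-collision of the light body
with a heavy one. {\bf Sect.\ \ref{sect:flight}} joins successive near-collisions,
for an itinerary that may be chosen step by step.

Each flight between two heavy bodies turns out to be an Euler step for an explicit
vector field. In {\bf Sect.\ \ref{sect:control}} we conclude that the
$(n+1)$-body problem imitates the control system (\ref{control}).

That system is analyzed in the next two sections, in which no parameter is small.
In {\bf Sect.\ \ref{sect:split}} we show that every cluster of three or more bodies
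can be split. {\bf Sect.\ \ref{sect:disp}} deduces, by induction over clusters and
length scales, that a dispersing state can always be reached.

The proofs of the theorems are completed in {\bf Sect.\ \ref{sect:proofs}}.

\medskip\noindent
{\bf Notation.} The light body has index $0$. We write
$\nu_{ij}:=(q_j-q_i)/r_{ij}$. The letters $c,C$ denote positive constants that may
change from line to line.

\section{Basic Definitions and Main Theorems}\label{sect:def}

We fix $n\geq3$, $d\in\{2,3\}$ and $m_1,\ldots,m_n>0$. The states $z=(q,\dot q)$ of
the heavy bodies with all $r_{ij}>0$ form the phase space $P$. The vector field and
the local flow of (\ref{H}) are denoted by $X_H$ and $\Phi^t$. The full problem is
\begin{equation}\label{newton}
\ddot q_i=\sum_{j\neq i}m_j\frac{q_j-q_i}{r_{ij}^3}\qquad(i,j\in\{0,\ldots,n\}),
\qquad m_0:=\vep\leq1.
\end{equation}
Following \cite{Kn}, we call $z\in P$ {\em non-collinear} (NC) if no three heavy
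bodies lie on a line. The {\em clearance} of a pair $\{i,j\}$ is the least distance
of another heavy body from the segment $[q_i,q_j]$.

\begin{definition}
A solution of (\ref{newton}) {\em disintegrates} if it exists without collisions
for all $t\geq0$, and the bodies split into clusters of one or two bodies with the
following properties. Each cluster has bounded diameter, and the velocities of the
barycentres of the clusters converge to pairwise distinct limits as $t\to\infty$.
\end{definition}

\begin{theorem}\label{thm:A}
Let $\cC\subset P$ be a compact set on which $H<0$, and let $\delta>0$. Then there
is $\vep_0>0$ such that for all $\vep\in(0,\vep_0)$ and all $z_*\in\cC$ there is a
non-empty open set of initial data for (\ref{newton}) with
\[
|z-z_*|<\delta,\qquad \eh\vep|\dot q_0|^2<\delta,\qquad
|q_0-q_i|>1\quad(i=1,\ldots,n),
\]
almost all of which lead to disintegrating solutions.
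\end{theorem}

\begin{theorem}\label{thm:B}
Let $\Lambda\subset P$ be non-empty, compact and $\Phi^t$-invariant. Assume that
\begin{enumerate}
\item[(i)] $\max_{z\in\Lambda}\|D\Phi^t(z)\|=e^{o(t)}$ as $t\to\infty$;
\item[(ii)] no solution in $\Lambda$ keeps all ratios of distances constant, and
none keeps three bodies on a line for all times.
\end{enumerate}
Then there are $C,\vep_0>0$ such that for all $\vep\in(0,\vep_0)$ there is a
non-empty open set of initial data for (\ref{newton}) with
\[
\dist(z,\Lambda)<C\vep,\qquad|\dot q_0|<C,\qquad
1<|q_0-q_i|<C\quad(i=1,\ldots,n),
\]
almost all of which lead to disintegrating solutions. These solutions reach a
dispersing state (Def.\ \ref{def:disp}) before time $C\ln(1/\vep)$.
\end{theorem}

\begin{remarks}
{\bf 1)} Theorem \ref{thm:B} applies to the maximal KAM tori of the planetary
problem with two or more planets \cite{Ar,Fe,CP}, on which $D\Phi^t$ grows at most
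polynomially. It also applies to the figure-eight solution \cite{CM} of the planar
three-body problem, which is linearly stable \cite{Ro}.

{\bf 2)} One cannot ask for a break-up into single bodies only, since the total
energy is negative for small $\delta$ and $\vep$.

{\bf 3)} The theorems do not answer Herman's question, in which all masses are
fixed. They also rely on the bodies being points: the light body comes within
distance $\cO(\vep)$ of the heavy ones and reaches speeds of order $\vep^{-1/2}$.
We give no lower bound for the measure of the open sets.
\end{remarks}

Let $M:=1+\sum_{i=1}^nm_i$. The next definition is used both for the $n$ heavy
bodies and for all $n+1$ bodies. Given clusters $\alpha,\beta$, we write
$R_{\alpha\beta}$ for the distance between their barycentres.

\begin{definition}\label{def:disp}
A state is {\em dispersing} if there are a partition into clusters of one or two
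bodies and numbers $\eta,R>0$ with $\eta^2R>100M$, such that
\[
\eh|\dot q_i-\dot q_j|^2-\frac{m_i+m_j}{r_{ij}}<-\eta^2
\]
for each two-body cluster $\{i,j\}$, and $R_{\alpha\beta}>R$,
$\dot R_{\alpha\beta}>\eta$ for all clusters $\alpha\neq\beta$.
\end{definition}

This condition is open, and it is invariant under the scaling
$(q,\dot q)\mapsto(\lambda q,\lambda^{-1/2}\dot q)$.

\begin{lemma}\label{lem:escape}
A solution of (\ref{newton}) that starts at a dispersing state either ends in a
collision or disintegrates.
\end{lemma}
\begin{proof}
Consider the maximal time interval on which the energies in Def.\ \ref{def:disp}
are at most $-\eta^2/2$ and all $R_{\alpha\beta}\geq\rho(t):=R+\eta t/2$. There the
relative position $x$ in a two-body cluster satisfies $|x|\leq2M/\eta^2\leq R/50$
and $|x||\dot x|\leq2M/\eta$. So different clusters have distance at least $\rho/2$.
The velocity of a barycentre and the energy of a pair therefore vary by at most
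\[
\int_0^\infty\frac{4M}{\rho^2}\,dt=\frac{8M}{\eta R}<\frac{\eta}{10}
\quad\mbox{and}\quad
\int_0^\infty\frac{2M}{\eta}\,\frac{16M}{\rho^3}\,dt
=\frac{32M^2}{\eta^2R^2}<\frac{\eta^2}{10},
\]
respectively. In particular the relative velocity of two barycentres keeps a
component larger than $4\eta/5$ in the direction of their initial separation. Thus
the assumed bounds hold as long as the solution exists. If it exists for all
$t\geq0$, it disintegrates. Otherwise the positions stay bounded, and by von
Zeipel's theorem \cite{McG} it ends in a collision.
\end{proof}

\section{The Single Scattering Process}\label{sect:single}

Near the heavy body $i$ we use the coordinates $x:=q_0-q_i$ and $z^i$. Here $z^i$
arises from $z$ by replacing $(q_i,\dot q_i)$ with the position and velocity of the
barycentre of the bodies $0$ and $i$, that is, with
\begin{equation}\label{zi}
(q_i,\dot q_i)+\frac{\vep}{m_i+\vep}\,(x,\dot x).
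\end{equation}
Then (\ref{newton}) takes the form
\begin{equation}\label{pert}
\ddot x=-(m_i+\vep)\frac{x}{|x|^3}+f(x,z^i,\vep),\qquad
\dot z^i=X_H(z^i)+\vep\,g(x,z^i,\vep).
\end{equation}
The functions $f,g$ are real-analytic, also at $x=0$ and $\vep=0$, as long as no
pair other than $\{0,i\}$ collides.

For the time being we continue collisions of $0$ with $i$ by reflection. By the
Levi-Civita or Kustaanheimo--Stiefel regularization \cite{StS}, the final state of
a perturbed Kepler problem like (\ref{pert}) is then a real-analytic function of
the initial state, the time and the parameters, provided that neither of the two
states is a collision.

We label near-collisions by the incoming relative velocity $W\neq0$ and the
outgoing direction $e\in S^{d-1}$, where $e\neq\hat W:=W/|W|$. The Kepler hyperbola
for the mass $m_i$ with asymptotic velocities $W$ and $|W|e$ has eccentricity
$\chi=2/|e-\hat W|$. It is given by
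\[
x=\frac{m_i\chi}{2|W|^2}\Big((\chi-\cosh u)(\hat W-e)+(\hat W+e)\sinh u\Big),
\]
the time since pericentre being $m_i|W|^{-3}(\chi\sinh u-u)$. These formulae are
analytic in $(W,e)$, including the collision case $e=-\hat W$.

\begin{definition}
$S_i(t,\zeta,W,e)$ is the solution of (\ref{newton}) with the following data at
time $t$: $z^i=\zeta$, and $(x,\dot x)$ is the state on the above hyperbola a time
$|W|^{-3}$ before pericentre.
\end{definition}

We put $W=w/h$ with $h$ small. For $s<0$ let $w_s:=w$, and for $s>0$ let
$w_s:=|w|e$.

\begin{lemma}\label{lem:single}
Let $\cK$ be a compact set of data $(\zeta,w,e,s)$ with $w\neq0$, $e\neq w/|w|$ and
$s\neq0$, such that in the configuration of $\zeta$ the segment $[q_i,q_i+sw_s]$
contains no heavy body other than $i$. Let $C_1>0$.

Then for small $h$ and $0\leq\vep\leq C_1h^2$ the solution $S_i(t,\zeta,w/h,e)$
exists between the times $t$ and $t+hs$. At time $t+hs$ we have
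\begin{equation}\label{C1}
(z,\,q_0,\,h\dot q_0)\longrightarrow(\zeta,\ q_i(\zeta)+sw_s,\ w_s)\qquad(h\to0),
\end{equation}
together with the first derivatives in $(\zeta,w,e,s)$, and
\begin{equation}\label{C0}
|\dot x|=|W|+\cO(h),\qquad z^i=\Phi^{hs}(\zeta)+\cO(\vep h).
\end{equation}
These statements are uniform on $\cK$ and in $\vep$.
\end{lemma}
\begin{proof}
The hypotheses are open, so we may replace $\cK$ by a compact neighbourhood. We
treat $s>0$; the other case is the same with time reversed.

{\bf 1)} The function $X(\sigma):=h^{-2}x(t+h^3\sigma)$ satisfies
\[
X''=-(m_i+\vep)\frac{X}{|X|^3}+h^4f,\qquad (z^i)'=h^3(X_H+\vep g),
\]
with initial data that depend analytically on $(\zeta,w,e)$ and not on $(h,\vep)$.
For $h=\vep=0$ it is a hyperbola, and $X'$ and $X/\sigma$ tend to $w_s$ uniformly
on $\cK$. Given a small $c>0$, we can thus choose $\sigma_0$ as large as we like
such that for all small $h$
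\begin{equation}\label{start}
|X'(\sigma_0)-w_s|<c/2,\qquad|X(\sigma_0)/\sigma_0-w_s|<c/2.
\end{equation}
By regularization, the state at $\sigma_0$ extends holomorphically to a complex
neighbourhood of the real data $(\zeta,w,e)$ that is independent of $(h,\vep)$. We
take this neighbourhood so small that (\ref{start}) holds on it.

{\bf 2)} Let $\sigma_0\leq\sigma\leq s/h^2$, and allow these complex data, reading
$|X|$ in the differential equation as $\sqrt{X\cdot X}$. As long as
$|X'-w_s|\leq c$, we have $|X-\sigma w_s|\leq c\sigma$ and $z^i=\zeta+\cO(h)$. For
small $c$ the light body then stays away from the other heavy bodies, and
$|X''|\leq C(\sigma^{-2}+h^4)$ with $C$ independent of $c$ and $\sigma_0$. The
integral of this bound is at most $C(\sigma_0^{-1}+sh^2)$, which is less than $c/2$
for large $\sigma_0$ and small $h$. So the inequalities persist up to
$\sigma=s/h^2$.

Also $z-z^i=\cO(\vep/h)=\cO(h)$ by (\ref{zi}). Since $c$ was arbitrary, this proves
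uniform convergence in (\ref{C1}). For one fixed $c$ it bounds the left side of
(\ref{C1}) on a fixed complex neighbourhood. By Cauchy's estimate the second
derivatives in $(\zeta,w,e)$ are then bounded, and hence the first derivatives
converge. Convergence of the $s$-derivatives is read off from (\ref{pert}).

{\bf 3)} The quantity $\eh|\dot x|^2-(m_i+\vep)/|x|$ starts at $\eh|W|^2+\cO(1)$.
Its derivative is $\LA f,\dot x\RA$, and the path of $x$ has bounded length. So
$|\dot x|^2=|W|^2+\cO(1)$ at time $t+hs$, which is the first estimate in
(\ref{C0}). The second one follows from (\ref{pert}) by Gronwall's inequality.
\end{proof}

\section{Flights between Near-Collisions}\label{sect:flight}

At each near-collision we keep a whole family of solutions, which have almost the
same past but leave in almost all directions. This lets us choose the next target
afterwards.

\begin{definition}
Let $\kappa>0$ be small. A {\em $\kappa$-fan at $i$} with {\em axis}
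$\nu\in S^{d-1}$ is a family of solutions
\[
S_i\big(t(e),\zeta(e),W(e),e\big)\qquad(e\in S^{d-1},\ |e-\nu|\geq\kappa),
\]
where $t,\zeta,W$ are $C^1$ functions with
\[
|\hat W-\nu|\leq\kappa/2,\qquad
|W|\,\|Dt\|\leq\kappa,\qquad\|D\zeta\|\leq\kappa,\qquad\|DW\|\leq\kappa|W|.
\]
For a member of the fan we call $v:=|W|$ its {\em speed}, and we set
$K:=\eh\vep v^2$. A fan {\em contains} another one if every solution of the second
belongs to the first.
\end{definition}

Within a $\kappa$-fan, $\zeta$ and $\ln v$ vary by $\cO(\kappa)$, and $t$ varies by
$\cO(\kappa/v)$. Constant functions $t,\zeta,W$ give a $\kappa$-fan for every
$\kappa$.

Let $b_{ij}(z)$ be the tangent vector to $P$ that adds $-\nu_{ij}/m_i$ to
$\dot q_i$ and $\nu_{ij}/m_j$ to $\dot q_j$.

\begin{lemma}\label{lem:flight}
Let $\cC\subset P$ be compact and $\rho,K_{\max}>0$. There is $\kappa>0$ such that
for every $\kappa'>0$ the following holds if $v_0$ is large enough.

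Suppose that a $\kappa$-fan at $i$ with axis $\nu$ has a member with $\zeta\in\cC$,
$v\geq v_0$ and $K\leq K_{\max}$. Suppose that at $\zeta$ the pair $\{i,j\}$ has
clearance at least $\rho$, and that $|\nu_{ij}-\nu|\geq\rho$. Then the fan contains
a $\kappa'$-fan at $j$. For each solution in the new fan, the data at $i$ and the
(primed) data at $j$ are related by $\hat W'=\nu_{ij}+o(1)$ and
\begin{equation}\label{euler}
\begin{split}
t'-t&=(r_{ij}+o(1))/v,\qquad v'=v-\dot r_{ij}+o(1),\\
\zeta'&=\Phi^{t'-t}(\zeta)+\vep v\,(b_{ij}+o(1)).
\end{split}
\end{equation}
Here the right sides are evaluated at $\zeta$, and the errors $o(1)$ tend to zero
uniformly as $v\to\infty$.
\end{lemma}

We say that the new fan arises by a {\em flight} from $i$ to $j$.

\begin{proof}
{\bf 1)} For small $\kappa$ the map $e\mapsto\nu_{ij}(\zeta(e))$ is a contraction
of the ball of radius $\rho/2$ around the given direction $\nu_{ij}$. Let $e_0$ be
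its fixed point. We take the member $e_0$ as reference, put $h:=1/v(e_0)$ and
normalize $t(e_0)=0$. We use the variables $\xi:=(\tau,\zeta,w)=(t/h,\zeta,hW)$,
and likewise $\xi'$.

{\bf 2)} We require $S_i(t,\zeta,W,e)$ and $S_j(t',\zeta',W',e')$ to have the same
state at time $hs_*$, where $s_*:=\eh r_{ij}(\zeta(e_0))$. Here $(\xi,e)$ is near
the reference value, $\xi'$ is near $(2s_*,\zeta(e_0),e_0)$, and
$|e'-e_0|\geq\kappa'$. By Lemma \ref{lem:single} this equation converges in $C^1$,
as $h\to0$, to
\[
\zeta'=\zeta,\qquad w'=|w|e,\qquad
q_i(\zeta)+(s_*-\tau)|w|e=q_j(\zeta')+(s_*-\tau')w'.
\]
Regarded as an equation for $(e,\xi')$, the limit has the solution
\begin{equation}\label{limit}
e=\nu_{ij}(\zeta),\qquad\tau'=\tau+r_{ij}(\zeta)/|w|,\qquad
\zeta'=\zeta,\qquad w'=|w|\,\nu_{ij}(\zeta).
\end{equation}
This solution is non-degenerate. Indeed, the linearized homogeneous equation
reduces to $(\tau'-\tau)\delta e+e\,\delta\tau'=0$ with $\delta e\perp e$. By the
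implicit function theorem there is, for small $h$, a solution
\[
e=F_h(\xi,e'),\qquad\xi'=G_h(\xi,e')
\]
that converges to (\ref{limit}) in $C^1$. The convergence is uniform, since the
reference data range over a compact set. As (\ref{limit}) does not involve $e'$,
the $e'$-derivatives of $F_h$ and $G_h$ are $o(1)$.

{\bf 3)} Now insert the given fan $\xi(e)$. The map $e\mapsto F_h(\xi(e),e')$ has
derivative $\cO(\kappa)$ and moves $e_0$ by $o(1)$. So it has a fixed point
$e(e')=e_0+o(1)$, which is $C^1$ in $e'$ with derivative $o(1)$. The function
$e'\mapsto G_h(\xi(e(e')),e')$ then has derivative $o(1)$, too. For small $h$ it
defines a $\kappa'$-fan at $j$ with axis $e_0$.

{\bf 4)} The formulae for $\hat W'$ and $t'$ follow from (\ref{limit}). At the
matching time, the vectors $\dot q_0-\dot q_i$ and $\dot q_0-\dot q_j$ have
direction $\nu_{ij}+o(1)$. By (\ref{C0}) their lengths are $v+\cO(h)$ and
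$v'+\cO(h)$. Their difference is $\dot q_j-\dot q_i$, which gives the formula for
$v'$. At the same time (\ref{zi}) gives $z^j-z^i=\vep v(b_{ij}+o(1))$. Together
with the second estimate in (\ref{C0}) this is the formula for $\zeta'$.
\end{proof}

\section{From Symbolic Dynamics to a Control System}\label{sect:control}

The equations (\ref{euler}) describe an Euler step, of length $t'-t$, for the
vector field
\[
X_{ij}:\qquad\dot z=X_H(z)+\frac{2K}{r_{ij}}\,b_{ij}(z),\qquad
\dot K=-2K\,\frac{\dot r_{ij}}{r_{ij}}
\]
on $P\times[0,\infty)$. A {\em control} is a piecewise continuous function
$u=(u_{ij})_{i<j}$ on a compact time interval with $u_{ij}\geq0$ and
$\sum u_{ij}=1$. It gives the equations of the vector field $\sum u_{ij}X_{ij}$,
that is,
\begin{equation}\label{control}
m_l\ddot q_l=\nabla_{q_l}U+2K\sum_{i<j}u_{ij}\nabla_{q_l}\ln r_{ij},\qquad
\dot K=-2K\sum_{i<j}u_{ij}\frac{\dot r_{ij}}{r_{ij}}.
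\end{equation}
These conserve momentum, angular momentum and the total energy $E:=H+K$. The end
points of their solutions are called {\em reachable} from the initial state. The
{\em gain} of a solution is $\Gamma:=-\int\sum u_{ij}\dot r_{ij}/r_{ij}\,dt$.

\begin{definition}
A {\em schedule} is a control that consists of finitely many stages, in each of
which one {\em active} pair has $u_{ij}=1$. It is {\em admissible} for an initial
state if along the solution the active pair always has positive clearance, and the
state is NC at both ends of every stage.
\end{definition}

\begin{lemma}\label{lem:schedule}
Consider a solution of (\ref{control}) whose initial state is NC. Then there are
schedules, admissible for that state, whose duration, end point and gain are
arbitrarily close to those of the given solution.
\end{lemma}
\begin{proof}
We work in a compact neighbourhood of the solution. If $q_l$ lies on the segment
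$[q_i,q_j]$, then
\[
X_{ij}=\frac{r_{il}}{r_{ij}}X_{il}+\frac{r_{lj}}{r_{ij}}X_{lj}.
\]
So if $\{i,j\}$ has clearance less than a small $\rho$, then up to $\cO(\rho)$ the
field $X_{ij}$ is a convex combination of the fields of two pairs that are shorter
by a definite amount. After boundedly many such replacements, any
$\sum u_{ij}X_{ij}$ is expressed, up to $\cO(\rho)$, by pairs of clearance at least
$\rho$. The same holds for the integrand of the gain.

Divide time into steps of length $\theta\ll\rho$. At the start of each step make
this replacement at the state actually reached. Then activate the resulting pairs
one after the other, for the corresponding fractions of $\theta$. Their clearance
stays above $\rho/2$. Each stage is analytic in time and starts at an NC state, so
an arbitrarily small change of its duration makes it end at an NC state. By
Gronwall's inequality the total error tends to zero with $\rho$ and $\theta$.
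\end{proof}

\begin{proposition}\label{prop:steer}
Let a schedule be admissible for $(z_*,K_*)\in P\times[0,\infty)$, with duration
$T$, gain $\Gamma$ and end point $(z_1,K_1)$. For every $\eta>0$ there are
$\kappa>0$ and a neighbourhood $N$ of $(z_*,K_*)$ such that for every $\kappa'>0$
the following holds if $v_0$ is large enough.

Suppose that a $\kappa$-fan arises by a flight and has a member with $v\geq v_0$
and $(\zeta,K)\in N$. Then it contains a $\kappa'$-fan, arising by further flights,
all of whose solutions satisfy
\begin{equation}\label{steer}
|t'-t-T|<\eta,\qquad|\zeta'-z_1|<\eta,\qquad|\ln(v'/v)-\Gamma|<\eta.
\end{equation}
If $K_*=0$, then in addition
\begin{equation}\label{drift}
|\zeta'-\Phi^{t'-t}(\zeta)|\leq CK,
\end{equation}
with $C$ depending only on $z_*$ and the schedule.
\end{proposition}
\begin{proof}
We apply Lemma \ref{lem:flight} repeatedly, with the following rule. Let the
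current fan be at $i$, and read off the elapsed time from any one of its members.
If it exceeds $T$, stop. If $i$ belongs to the pair that is active at that time,
fly to its partner. Otherwise fly to one of the two active bodies.

As long as the data stay close to the scheduled solution, the hypotheses of Lemma
\ref{lem:flight} hold with a fixed $\rho$. Within a stage, the clearance is bounded
below and the new direction is almost opposite to the axis. Near the ends of a
stage the configuration is NC. So all clearances are bounded below there, and so
are all differences $|\nu_{ij}-\nu_{li}|$ between an outgoing and an incoming
direction.

Every solution in the current fan belongs to all earlier fans. By (\ref{euler}) its
data $(\zeta,\ln v)$ form an Euler polygon for the scheduled equations, with
$K=\eh\vep v^2$. The steps have length $\cO(1/v)$ and relative error $o(1)$, except
for a bounded number of steps near the end of each stage. In the variables
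$(\zeta,\ln v)$ the equations are Lipschitz, uniformly in $\vep$, while $K$ is
bounded. So Gronwall's inequality keeps the polygon as close to the scheduled
solution as we wish, if $N$ and $\kappa$ are small and $v_0$ is large. By induction
the rule can be followed up to time $T$, and (\ref{steer}) holds.

There are $\cO(v)$ flights, and each deviates from $\Phi$ by $\cO(\vep v)$. Summing
these deviations gives (\ref{drift}).
\end{proof}

\section{Splitting a Cluster}\label{sect:split}

From now on until Sect.\ \ref{sect:proofs} we study (\ref{control}) with $K>0$. For
$a=(a_{ij})\neq0$ with $a_{ij}\geq0$ we introduce the {\em barrier potential}
\[
B_a(q):=\sum_{i<j}\frac{a_{ij}}{r_{ij}^2}.
\]
Let $X_a$ be the vector field (\ref{control}) with the feedback control
$u_{ij}=a_{ij}/(r_{ij}^2B_a)$. It conserves
\[
J_a:=K/B_a,
\]
and on the level $J_a=\lambda$ the bodies move with the Hamiltonian
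$H+\lambda B_a$. If all $a_{ij}>0$ (for short, $a>0$), then conservation of energy
bounds the distances from below and the velocities from above along each orbit. So
in that case $X_a$ is complete.

In this section we consider (\ref{control}) for any $k\geq3$ bodies, with their
barycentre at rest at the origin and with fixed total energy $E$. The state space
is then
\[
\Omega:=\{z\mid H(z)<E\},\qquad K=E-H.
\]
We use the mass inner product $\LA q,q'\RA=\sum m_i\,q_i\cdot q_i'$, and write
$p:=\dot q$ and $I:=|q|^2$. On $\Omega$ the field $X_a$ equals $-B_a$ times the
Hamiltonian vector field of $J_a$.

\begin{lemma}\label{lem:rank}
Near each point of $\Omega$, every $O(d)$-invariant quadratic form in $(q,p)$ is a
smooth function of finitely many of the $J_a$, $a>0$, and their iterated Poisson
brackets. This holds for every $d\geq1$.
\end{lemma}
\begin{proof}
Let $\cA$ be the set of germs, at the given point, of all such smooth functions. It
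is closed under Poisson brackets and under composition with smooth functions.

{\bf 1)} Since $1/J_a=\sum a_{ij}/(Kr_{ij}^2)$, all $Kr_{ij}^2$ lie in $\cA$. So do
$J:=KI$ and all {\em shape functions}, by which we mean smooth functions of the
ratios of the distances.

{\bf 2)} We show that $I\in\cA$. Let $\{1,2\}$ be a closest pair at the given
point. Let $\Pi$ be the orthogonal projection for which $1-\Pi$ moves $q_1$ and
$q_2$ to their barycentre. Then $g:=|\Pi q|^2/I$ is a shape function, and its
bracket with $J$ is a non-zero constant multiple of
\[
G:=\LA\Pi q,p\RA-gD,\qquad D:=\LA q,p\RA.
\]
So $G\in\cA$. The Hamiltonian flow of $G$ conserves $I$ and $D$. With
$p^\perp:=p-Dq/I$, its equations are $q'=(\Pi-g)q$ and
$(p^\perp)'=-(\Pi-g)p^\perp$. Setting $A_s:=e^{s\Pi}$, we get
\[
q(s)=\frac{|q|}{|A_sq|}A_sq,\qquad
p^\perp(s)=\frac{|A_sq|}{|q|}A_{-s}p^\perp.
\]
Along this flow, with $\tilde U(q):=|q|\,U(q)$,
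\[
J(s)=IE-\eh D^2-\eh|A_sq|^2|A_{-s}p^\perp|^2+\sqrt I\,\tilde U(A_sq).
\]
All terms but the last are linear combinations of $1$, $e^{2s}$ and $e^{-2s}$, and
are annihilated by $\partial_s^3-4\partial_s$. The derivatives of $J(s)$ at $s=0$
are iterated brackets with $G$. Therefore
\[
\sqrt I\,\psi_l\in\cA\qquad\mbox{for}\quad
\psi_l:=\partial_s^l(\partial_s^3-4\partial_s)\,\tilde U(A_sq)\big|_{s=0},
\quad l\geq0.
\]
The $\psi_l$ are shape functions. Since $k\geq3$ and no other body lies on
$[q_1,q_2]$, the function $s\mapsto\tilde U(A_sq)$ is analytic on $(-\infty,0]$ and
asymptotic to a positive multiple of $e^{-s}$ as $s\to-\infty$. So it is not a
linear combination of $1$ and $e^{\pm2s}$. Hence some $\psi_l$ is non-zero at the
given point, and $I\in\cA$.

{\bf 3)} It follows that all $r_{ij}^2$, the function $K=J/I$ and
$\eh|p|^2=E+U-K$ lie in $\cA$. In Jacobi coordinates the $r_{ij}^2$ span the forms
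$\LA Sq,q\RA$, where $S$ is a symmetric $(k-1)\times(k-1)$ matrix. Two brackets
with $|p|^2$ give $\LA Sp,p\RA$. Brackets between these two kinds of forms give
$\LA Sq,S'p\RA$, and the products $S'S$ span all matrices.
\end{proof}

\begin{proposition}\label{prop:split}
From every state in $\Omega$ one can reach a sequence of states of one of the
following two kinds.
\begin{enumerate}
\item[(a)] $\diam(q)\to\infty$, while the distances are bounded below and $p$ and
$K$ are bounded. If $E<0$, then $K$ is also bounded away from zero.
\item[(b)] $K\to\infty$ and $K\diam(q)\to\infty$, while $U+|p|^2\leq CK$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $Y$ be the closure in $\Omega$ of the reachable set. It is forward invariant
under each $X_a$, $a>0$, and it suffices to find the sequence in $Y$.

If one of these fields has an unbounded forward orbit in $Y$, we obtain (a). For
the last claim in (a), note that $E<0$ implies $U\geq|E|$, so that $B_a$ is bounded
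below. We may therefore assume that all these forward orbits are bounded. They are
then relatively compact in $\Omega$.

{\bf 1)} Choose $z_0\in Y$ whose positions and velocities span a subspace
$F\subset\bR^d$ of least dimension. Let $L$ be the angular momentum,
$L_0:=L(z_0)$, and
\[
\Sigma:=\{z\in\Omega\mid\mbox{all }q_i,p_i\in F,\ L(z)=L_0\},\qquad
Y_0:=Y\cap\Sigma.
\]
We claim that $Y_0$ is open and closed in $\Sigma$. Closedness is clear.

Let $\cM$ be the open subset of states in $\Sigma$ that span $F$. By minimality
$Y_0\subset\cM$. In Jacobi coordinates a state of $\cM$ is an injective linear map
$z:F^*\to\bR^{2(k-1)}$, and $L(z)$ is the pull-back of the standard symplectic form
$\omega$. So $L$ is a submersion there, and $\cM$ is a manifold carrying a smooth
Liouville measure $\mu$. The fields $X_a$ leave $\cM$ invariant and preserve
$\mu/B_a$.

A variation $\delta z$ is tangent to $\cM$ if and only if the form
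$\omega(\delta z\,\cdot,z\,\cdot)$ is symmetric. As $z$ is injective, this means
that $\delta z=\xi z$ with $\xi\in\mathfrak{sp}(2(k-1),\bR)$. The fields
$z\mapsto\xi z$ are the Hamiltonian fields of the invariant quadratic forms. By
Lemma \ref{lem:rank}, applied in $F$, the fields $X_a$ and their Lie brackets
therefore span the tangent spaces of $\cM$.

We use two facts about such families of vector fields, see \cite{AS}, Chapters 5
and 8. By Krener's theorem, each point lies in the closure of the interior of the
set that it reaches in forward time. By Chow's theorem, the set that it reaches
using both directions of time is open.

The first fact shows that the interior of $Y_0$ in $\cM$ is dense in $Y_0$. Fix
$a>0$. The points of $Y_0$ whose forward $X_a$-orbit stays in a given compact
subset of $\cM$ form a forward invariant set of finite measure, and countably many
such sets cover $Y_0$. By Poincar\'e's recurrence theorem, recurrent points are
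thus dense in $Y_0$. The backward orbit of a recurrent point lies in the closure of
its forward orbit. Hence $Y_0$ is also backward invariant under $X_a$. By Chow's
theorem $Y_0$ is open, which proves the claim.

Consequently $Y_0$ contains every path in $\Sigma$ that starts in $Y_0$.

{\bf 2)} Suppose that $L_0=0$. We first scale $p$ down to zero. Then we shrink the
configuration by a large factor, and finally we move a closest pair towards its
barycentre. Along this path $H<E$. At its end $K=E+U\to\infty$, while $\diam(q)$
stays bounded below. This gives (b).

{\bf 3)} Suppose that $L_0\neq0$, so that $\dim F\in\{2,3\}$. Starting from any
state in $Y_0$, we decrease $H$ along a path in $\Sigma$ in three steps.

First we move $p$ along a straight line to the velocity of least kinetic energy
with angular momentum $L_0$. That is a rigid rotation. If $\dim F=3$, then $q$ is
not collinear, since otherwise the new state would be planar. In that case we next
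turn the rotating configuration until its axis of largest moment of inertia is
parallel to $L_0$. The kinetic energy is now $|L_0|^2/(2I_{\max})$, where
$I_{\max}\in[\frac23I,I]$ is that moment of inertia; for $\dim F=2$ we put
$I_{\max}:=I$. Lastly we minimize $H$ over the scalings $(\lambda q,p/\lambda)$.
We arrive at a state in $Y_0$ with
\begin{equation}\label{virial}
H=-\frac U2=-\frac{\Theta(q)}{2|L_0|^2},\qquad\Theta:=U^2I_{\max}.
\end{equation}
None of the three steps changes $\Theta$.

Suppose that $\Theta$ is bounded on $Y_0$. A maximizing sequence of states
satisfying (\ref{virial}) has $U$, $1/U$, $I$ and $p$ bounded. So the maximum is
attained at a rigidly rotating state in $Y_0$. Nearby configurations carry nearby
states of $\Sigma$, which lie in $Y_0$. Thus $\Theta$ has a local maximum at some
configuration $q_*$.

This is impossible for $k\geq3$, by the following version of an argument of
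Moeckel (compare \cite{Mo2}). Let $\rho^2$ be the moment of inertia about the fixed
axis that realizes $I_{\max}(q_*)$. Then $\rho U\leq\sqrt\Theta$ with equality at
$q_*$, so that $\rho U$ has a local maximum there. The function $\rho$ is the norm
of the projection of $q$ to a subspace of dimension $2(k-1)$. At a critical point
of $\rho U$ we have $\partial_\rho U=-U/\rho$, and therefore
\[
\Delta(\rho U)=\rho\,\Delta U+2\partial_\rho U+(2k-3)\frac U\rho
=\rho\,\Delta U+(2k-5)\frac U\rho>0,
\]
since $\Delta U\geq0$ in dimensions two and three. This is a contradiction.

So there are states in $Y_0$ satisfying (\ref{virial}) with $\Theta\to\infty$. For
them $|p|^2=U\to\infty$, $K=E+U/2$ and $U\sqrt I\geq\sqrt\Theta\to\infty$. This
gives (b).
\end{proof}

\section{Complete Dispersal}\label{sect:disp}

We first record the behaviour of a purely repulsive system.

\begin{lemma}\label{lem:repel}
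Let finitely many point masses interact by the potential
$\sum_{i<j}a_{ij}/r_{ij}^2$ with all $a_{ij}>0$. Then along every solution all
$\dot r_{ij}$ have positive limits as $t\to\infty$.
\end{lemma}
\begin{proof}
Let $f_{ij}:=2a_{ij}/r_{ij}^3$. For a set $S$ of bodies consider the convex
function $\rho_S:=\sum_{\{i,j\}\subset S}m_im_jr_{ij}$. Since $x\mapsto x/|x|$ is a
monotone map, a repulsive force between $i$ and $j$ contributes non-negatively to
the second derivative of $m_ir_{il}+m_jr_{jl}$. Hence
\[
\ddot\rho_S\geq\sum_{\{i,j\}\subset S}(m_i+m_j)f_{ij}
-C\sum_{i\in S,\ j\notin S}f_{ij}.
\]
First let $S$ consist of all bodies. As $\dot\rho_S$ is bounded, all $f_{ij}$ are
integrable in time, and the velocities converge.

Suppose that a maximal set $S$ of bodies with equal limit velocity has at least two
elements. Then $\dot\rho_S\to0$ and $\rho_S=o(t)$. So for large $t$
\[
\ddot\rho_S\geq2c\rho_S^{-3}-Ct^{-3}\geq c\rho_S^{-3}.
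\]
Thus $\dot\rho_S$ increases to zero, and $\rho_S$ is bounded. But then
$\ddot\rho_S$ is bounded away from zero, a contradiction. So the limit velocities
are distinct, which proves the lemma.
\end{proof}

\begin{proposition}\label{prop:disp}
From every $(z,K)\in P\times(0,\infty)$ with $H(z)+K<0$, the control system
(\ref{control}) can reach a dispersing state.
\end{proposition}
\begin{proof}
We may assume that the barycentre is at rest. The system (\ref{control}) is
invariant under the scaling
\[
(q,\dot q,K,t)\mapsto(\lambda q,\lambda^{-1/2}\dot q,\lambda^{-1}K,\lambda^{3/2}t).
\]
So it suffices to find a dispersing state in the set $\mathcal R$ of all rescalings
of reachable states. This set is forward invariant under all controls. Below we
pass to subsequences without comment.

{\bf 1) Clusters.} A {\em cluster sequence} is a sequence in $\mathcal R$, together
with a partition of the bodies into clusters, such that
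\begin{itemize}
\item the velocities converge, and $K$ converges to a positive number;
\item $q_i-q_j$ has a non-zero limit if $i\neq j$ are in the same cluster, and
$r_{ij}\to\infty$ otherwise.
\end{itemize}
The constant sequence $(z,K)$ is one, with a single cluster. Choose a cluster
sequence with the largest possible number of clusters. If that number is one,
choose the constant sequence.

Apply a fixed control to all members of the sequence. Forces between different
clusters tend to zero, as do the corresponding rates $\dot r_{ij}/r_{ij}$. So on
bounded time intervals the motions converge to that of isolated clusters which
share the variable $K$.

In this limit we split $K=K_0+\sum_\alpha K_\alpha$, with a share $K_\alpha>0$ for
each cluster $\alpha$ of at least two bodies. We take $K_0>0$ if there are several
clusters, and $K_0=0$ otherwise. Each cluster can then be controlled separately,
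using its own share. Indeed, controls $u^\alpha$ are combined by setting
$u_{ij}:=u^\alpha_{ij}K_\alpha/K$ for $i,j\in\alpha$. The remaining weight $K_0/K$
is put on a pair from different clusters, and $K_0$ stays constant.

Suppose that a cluster $\alpha$ has at least three bodies. We apply Prop.\
\ref{prop:split} to it, and let every other cluster with a share follow some $X_a$
with $a>0$. In those clusters the distances stay bounded below, and the velocities
and shares stay bounded.

In case (a) the total $K$ stays bounded away from zero, because $K_0>0$ or $E<0$.
A diagonal choice then gives a cluster sequence in which $\alpha$ is split and the
old clusters remain apart. In case (b) we rescale by $\lambda=K_\alpha$. Then $K$
tends to one, the velocities are bounded, the distances are bounded below, and the
diameter of $\alpha$ diverges. Again a diagonal choice gives more clusters. Both
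cases contradict maximality.

So every cluster has at most two bodies. In particular there are several clusters,
and $K_0>0$. For a two-body cluster $\alpha$, with distance $r_\alpha$ and internal
energy $H_\alpha$, put $a_\alpha:=K_\alpha r_\alpha^2$ in the limit. Then
\begin{equation}\label{bound}
H_\alpha+a_\alpha/r_\alpha^2<0,
\end{equation}
since otherwise the barrier $a_\alpha/r_\alpha^2$ would drive the two bodies apart,
and we would again get more clusters.

{\bf 2) Groups.} It remains to make the clusters recede from each other. Their
distances may diverge at very different rates, so we treat one length scale after
another. The constants $a_\alpha$ are now fixed. We consider sequences in
$\mathcal R$ with the following properties:
\begin{itemize}
\item the velocities and $K$ are bounded, and all $R_{\alpha\beta}\to\infty$;
\item the left sides of (\ref{bound}) stay below a negative constant;
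\item $K_0:=K-\sum_\alpha a_\alpha/r_\alpha^2$ is bounded away from zero;
\item the clusters are partitioned into {\em groups}, and
$\liminf\dot R_{\alpha\beta}>0$ for clusters $\alpha\neq\beta$ in the same group;
\item if there are several groups, then $R_{\alpha\beta}=o(R)$ within each group,
where $R$ is the least distance between clusters of different groups.
\end{itemize}
Part 1) gives such a sequence, with one group for each cluster. We show that the
number of groups can be reduced if it exceeds one.

To {\em load} a non-empty set of pairs of clusters means to follow the Hamiltonian
$H+B_a$ with the following coefficients. Inside a two-body cluster we take
$a_\alpha$. For a loaded pair $\{\alpha,\beta\}$ we take
\[
a_{ij}:=\gamma\,m_im_jR_{\alpha\beta}^2\qquad(i\in\alpha,\ j\in\beta),
\]
using the present value of $R_{\alpha\beta}$. All other $a_{ij}$ vanish. The number
$\gamma$ is determined by $B_a=K$, and it is bounded above and away from zero.

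First we load the pairs of clusters from different groups, for a time $\theta R$
with a small fixed $\theta$. Consider the interval on which the loaded distances
stay within a factor two of their initial values, the other distances between
clusters are at least $R_{\alpha\beta}(0)+ct$, and the energies (\ref{bound}) stay
below a negative constant.

On that interval the load causes accelerations $\cO(1/R)$, and the time integral of
the gravitational force between clusters is $o(1)$. So the velocities of the
barycentres change by $\cO(\theta)+o(1)$. The load is proportional to the masses,
so it changes the relative acceleration inside a two-body cluster only by
$\cO(R^{-2})$. Hence the energies (\ref{bound}) change by $o(1)$. For small $c$ and
$\theta$ the interval is therefore all of $[0,\theta R]$.

At its end every ratio $R_{\alpha\beta}/R$ has a limit in $(0,\infty]$. We define
new groups by joining the clusters for which that limit is finite. Old groups stay
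together, and at least two of them merge.

Next we load all pairs of clusters. Measure the barycentres and the time in units
of $R$. Then gravity between clusters and the forces between different new groups
disappear in the limit, and each new group converges to a system as in Lemma
\ref{lem:repel}. So after a fixed rescaled time, all clusters within a new group
recede from each other at speeds bounded away from zero. As before, the energies
(\ref{bound}) have changed by $o(1)$. The distances have changed by bounded
factors, so that $K_0$ is still bounded away from zero. Thus all listed properties
hold for the new groups.

By induction we arrive at a single group. Late members of that sequence are
dispersing.
\end{proof}

\section{Proofs of the Main Theorems}\label{sect:proofs}

\begin{proof}[Proof of Thm.\ \ref{thm:A}]
NC states are dense and $\cC$ is compact. So it suffices to treat one NC state
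$z_*$ with $H(z_*)<0$. Choose $K_*\in(0,\delta)$ with $H(z_*)+K_*<0$. By Prop.\
\ref{prop:disp} and Lemma \ref{lem:schedule} there is a schedule, admissible for
$(z_*,K_*)$, that ends at a dispersing state $z_1$.

{\bf 1) Entry.} Take the constant fan at body $1$ with $\zeta=z_*$ and speed
$v=\sqrt{2K_*/\vep}$. Choose $\hat W$ not parallel to any $\nu_{1j}$. Apply Lemma
\ref{lem:single} with a fixed, large negative $s$. For small $\vep$ it shows that,
shortly before the near-collision, the members of the fan satisfy the inequalities
of the theorem. We take that moment as the initial time.

{\bf 2) Steering.} As $\vep\to0$, the speed $v$ diverges. We make one flight to
body $2$ and then apply Prop.\ \ref{prop:steer}. This gives a fan, at some body
$i$, whose data $\zeta$ are as close to $z_1$ as we like.

{\bf 3) Exit.} In that fan choose a direction $e$ that is not parallel to any
$\nu_{ij}(z_1)$. Apply Lemma \ref{lem:single} with a fixed, large positive $s$.
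After a time $\cO(1/v)$ the light body is far from all heavy bodies and recedes
from them at a speed of order $v$, while their state has changed by $o(1)$. With
the light body as one more cluster, the state of all $n+1$ bodies is dispersing.

{\bf 4) Collisions.} The regularized flow is continuous, and dispersing states form
an open set. So an open set of initial data satisfies the inequalities of the
theorem and reaches a dispersing state. The initial data whose solution ends in a
collision have measure zero \cite{Sa,FK}. For all other data in our open set no
regularization is needed, and by Lemma \ref{lem:escape} the solution disintegrates.
\end{proof}

\begin{proof}[Proof of Thm.\ \ref{thm:B}]
We first accelerate the light body, so fast that its energy grows more rapidly than
the deviation of the heavy bodies from $\Lambda$.

{\bf 1) Gain along $\Lambda$.} Let $\beta(z)\geq0$ be the mean of the rates
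$\dot r_{ij}/r_{ij}$ minus their minimum. Let $A(z)\geq0$ be the least area of a
triangle formed by three heavy bodies. By (ii) and analyticity, neither function
vanishes on a time interval along a solution in $\Lambda$. By compactness there are
$\gamma,A_0>0$ with
\[
\int_0^1\beta(\Phi^t(z))\,dt\geq2\gamma,\qquad
\max_{0\leq t\leq1}A(\Phi^t(z))\geq3A_0\qquad(z\in\Lambda).
\]
The time integral of each $\dot r_{ij}/r_{ij}$ is bounded on $\Lambda$. So for
$K=0$, the control that always activates a pair of least rate has gain at least
$2\gamma T-C$ after time $T$.

By (i) there is $\ell=e^{o(T)}\geq1$ such that
\[
|\Phi^t(\zeta)-\Phi^t(z)|\leq\ell\,|\zeta-z|\qquad(0\leq t\leq T+2)
\]
whenever $z\in\Lambda$ and $\zeta$ is close enough to $z$. We fix $T$ so large that
the above gain exceeds $\gamma T+2$, and that $e^{2\gamma T}\geq2\ell$.

Let $\Lambda_1:=\{z\in\Lambda\mid A(z)\geq A_0\}$. By Lemma \ref{lem:schedule},
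each $(z,0)$ with $z\in\Lambda_1$ has an admissible schedule of duration less than
$T+\frac32$ and gain larger than $\gamma T+1$, which ends at a state with $A>2A_0$.
We apply Prop.\ \ref{prop:steer} to these schedules with a small $\eta$, and cover
$\Lambda_1\times\{0\}$ by finitely many of the resulting neighbourhoods. This gives
constants $\kappa$, $v_0$, $C$ that do not depend on $\vep$.

{\bf 2) Acceleration.} Start as in the proof of Thm.\ \ref{thm:A} with a constant
fan at time $0$, now with $\zeta=z_*\in\Lambda$, $A(z_*)\geq3A_0$, and with a large
speed that does not depend on $\vep$. By Lemma \ref{lem:single} and (\ref{zi}) the
initial data satisfy the inequalities of the theorem. Make one flight, and then
apply the schedules of part 1) one after another.

For a solution in the fan obtained after $l$ schedules, let $(t_l,\zeta_l,K_l)$ be
its data, and put $\Delta_l:=|\zeta_l-\Phi^{t_l}(z_*)|$. By (\ref{euler}),
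(\ref{steer}) and (\ref{drift}), with a constant $C$ independent of $\vep$ and $l$,
\[
\Delta_0\leq CK_0,\qquad
2\ell K_l\leq K_{l+1}\leq CK_l,\qquad
\Delta_{l+1}\leq\ell\Delta_l+CK_l.
\]
By induction $\Delta_l\leq CK_l$. So as long as $K_l$ is below a small constant
$\delta$, independent of $\vep$, the point $(\zeta_l,K_l)$ lies in one of the
chosen neighbourhoods, and the next schedule can be applied. As $K_0$ is of order
$\vep$, after $\cO(\ln(1/\vep))$ schedules some member of the fan has
$\delta\leq K\leq C\delta$.

{\bf 3) Break-up.} By the Lagrange--Jacobi identity $\ddot I=4H+2U$, the energy $H$
is negative on $\Lambda$. So for small $\delta$ the data $(\zeta,K)$ of that member
lie in a compact set, independent of $\vep$, of NC states with $K>0$ and $H+K<0$.
By Prop.\ \ref{prop:disp} and Lemma \ref{lem:schedule}, each point of that set hasan admissible schedule ending at a dispersing state. We cover the set by finitely
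many of the corresponding neighbourhoods from Prop.\ \ref{prop:steer}.

The speed is now of order $\vep^{-1/2}$. So for small $\vep$ the last schedule of
part 2) yields a $\kappa'$-fan with $\kappa'$ as small as these finitely many
schedules require. We conclude by parts 2)--4) of the proof of Thm.\ \ref{thm:A},
which take a bounded time.
\end{proof}

\begin{remarks}
{\bf 1)} For $\vep=0$ the heavy bodies are not perturbed, and condition (i) is not
needed in parts 1) and 2) of the last proof. The nested fans then yield a solution
of the regularized {\em restricted} $(n+1)$-body problem whose speeds at successive
near-collisions grow exponentially in time.

{\bf 2)} We do not know whether a speed independent of $\vep$ suffices in the full
generality of Thm.\ \ref{thm:A}, nor whether the light body can start on a bound
orbit.
\end{remarks}

\end{document}
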